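\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\TSP}{\mathrm{ATSP}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\cv}{\overset{\mathrm{(d)}}{\longrightarrow}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{\bf The limit law of the gap between the random assignment and asymmetric travelling salesman problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of the complete directed graph on $n$ vertices independent uniform costs. The cheapest tour costs at least as much as the cheapest assignment. Frieze and Sorkin showed that the difference is $O(\log^2 n/n)$ with high probability and has mean $\Omega(1/n)$. We prove that $n$ times the difference converges in distribution to an explicit infinitely divisible law, whose mean is $\int_0^\infty \log\frac{e^x-1}{e^x-1-x}\dd x\approx 2.84$. We also prove that the Held--Karp bound is within $o(1/n)$ of the cheapest tour. The proof splits the directed graph of possible changes to the optimal assignment into a spanning tree and conditionally independent back edges. The tree is generated exactly by a coalescing forest. A bounded number of cheap back edges then suffices to close long paths of the tree into each of the cycles needed to turn the assignment into a tour.
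\end{abstract}

\section{Introduction and main result}

Hard optimisation problems are often attacked by dropping a constraint and solving the easier problem that remains. For the asymmetric travelling salesman problem, dropping the requirement that the route be connected leaves the assignment problem. On random instances very little is lost in this way. In this paper we determine how much.

Let $X=(X_{ij})_{i,j\in[n]}$ be a matrix of independent and identically distributed non-negative costs. A permutation $\rho$ of $[n]$ has cost $\sum_i X_{i\rho(i)}$. We call the cycles of $\rho$ its \emph{subtours}, and we call $\rho$ a \emph{tour} if it has only one. Write $\AP$ for the least cost of a permutation and $\TSP$ for the least cost of a tour. For $k\geq0$, let $\AP_k$ be the least cost of a permutation with no subtour of length at most $k$. Thus $\AP_0=\AP$, and $\AP_1$ is the assignment problem with loops forbidden. The \emph{Held--Karp bound} $\HK$ \cite{HK} is the minimum of $\sum_{i,j}X_{ij}x_{ij}$ over doubly stochastic matrices $x$ such that $\sum_{i\in S,j\notin S}x_{ij}\geq1$ for every non-empty $S\subsetneq[n]$. We have $\AP\leq\HK\leq\TSP$.

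The assignment problem is well understood. For uniform or exponential costs, Aldous \cite{Aldous} proved that $\E[\AP]\to\pi^2/6$. For exponential costs, Linusson and W\"astlund \cite{LW} and Nair, Prabhakar and Sharma \cite{NPS} proved Parisi's exact formula for the mean. The study of the gap $\TSP-\AP$ began with Karp \cite{Karp}, who patched together the subtours of the optimal assignment and showed that, for uniform costs, the gap tends to $0$. Karp and Steele \cite{KS} obtained the bound $O(n^{-1/2})$, and Dyer and Frieze \cite{DF} the bound $O(\log^4n/(n\log\log n))$. The best estimates known to us are the following.

\begin{thm}[Frieze and Sorkin \cite{FS}]\label{thm:FS}
Let the costs be uniform on $[0,1]$. There are constants $c_0,c_1>0$ such that $\TSP-\AP\leq c_1\log^2n/n$ with high probability, and $\E[\TSP-\AP]\geq c_0/n$.
\end{thm}

This leaves the order of the gap open. The optimal assignment has about $\log n$ subtours, so even a cost of $1/n$ per subtour would give $\log n/n$. We show that the order is $1/n$, and we find the limit law.

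We first describe the limit. Let
\[
g(x)=\frac{x}{e^x-1}\quad (x>0),\qquad g(x)=1\quad(x\leq0).
\]
Take independent random variables $N_\ell$ and $M_{\ell,i}$, for $\ell,i\geq1$, where $N_\ell$ is Poisson with mean $1/\ell$ and $\pr[M_{\ell,i}>x]=g(x)^\ell$. Put
\[
\Xi_k=\sum_{\ell>k}\ \sum_{i=1}^{N_\ell}M_{\ell,i}.
\]
We check in Section~\ref{sec:further} that $0<\Xi_k<\infty$ almost surely.

\begin{thm}\label{thm:main}
Suppose that $\pr[X_{11}\leq x]=x+O(x^2)$ as $x\downarrow0$. Then, for every fixed $k\geq0$,
\[
n(\TSP-\AP_k)\cv\Xi_k\qquad\text{as }n\to\infty.
\]
In particular, $n(\TSP-\AP)\cv\Xi_0$. Moreover, $n(\TSP-\HK)\to0$ in probability.
\end{thm}

The hypothesis covers the uniform and the standard exponential distributions. The limit has a simple meaning. Forbidding one edge of the optimal assignment raises the optimum by an amount called the \emph{tolerance} of that edge, a quantity used in branch-and-bound algorithms \cite{TGGS}. After multiplication by $n$, a typical tolerance has tail $g$. A tour must give up an edge of every subtour, and the least tolerance on a subtour of length $\ell$ has tail $g^\ell$. We prove that these least tolerances add up, and that joining the pieces into one tour costs only $o(1/n)$ more. Theorem~\ref{thm:main} concerns convergence in distribution; we do not prove that the means converge.

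\bigskip

Our method comes from the work of Goldschmidt and Stephenson \cite{GS} on the critical random directed graph. They separate that graph into a spanning forest with a known law and back edges which are independent given the forest. Its cycles then consist of long paths of the forest, closed by a bounded number of back edges. We apply this idea to the directed graph whose cycles are the possible changes to the optimal assignment. A tree of shortest paths replaces their depth-first forest. This tree turns out to be tall, so cycles which follow it for a long time are almost free.

Several other ingredients are borrowed. Conditioning on an optimal basis goes back to Karp \cite{Karp2} and to Dyer, Frieze and McDiarmid \cite{DFM}. The uniformity of the optimal permutation has been central to patching since \cite{Karp}. The process which generates our tree is Pitman's coalescing forest \cite{Pitman} with immigration, and the law of its immigration times is a theorem of \cite{NPS}. We prove what we need about the tree from scratch, and do not claim that its description is new in itself. Apart from textbook facts, the one result we quote is a formula of Boccara \cite{Boccara} on products of cycles.

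\bigskip

Section~\ref{sec:graph} constructs the tree and identifies its law. Section~\ref{sec:back} describes its geometry and uses back edges to build cheap cycles. Section~\ref{sec:tol} finds the limiting distribution of the tolerances. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:further} records some properties of the limit.

\section{Some graph theory}\label{sec:graph}

\subsection{Basic terminology}

\noindent\textbf{Conventions.} Until Section~\ref{sec:general} we work with a matrix $C$ of independent exponential costs of \emph{mean $n$}, so that the gap will be of order $1$. We write $C(\rho)=\sum_iC_{i\rho(i)}$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$. It holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. The notation $\tO(\cdot)$ hides a fixed power of $\log n$, and $c$ is a positive constant which may decrease from line to line. We take $n$ large and omit integer parts.

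\medskip
\noindent\textbf{The exchange digraph.} Let $\pi$ be the optimal permutation. \emph{Potentials} are numbers $\alpha_i$ and $\beta_j$, attached to the rows and the columns respectively, such that
\begin{equation}\label{eq:dual}
C_{ij}\geq\alpha_i-\beta_j
\end{equation}
for all $i,j$, with equality when $j=\pi(i)$. We fix a choice of potentials in the next subsection. The \emph{exchange digraph} is the complete directed graph on $[n]$ in which vertex $z$ stands for row $z$ together with column $\pi(z)$. Put $\alpha(z)=\alpha_z$ and $\beta(z)=\beta_{\pi(z)}$, and give the edge $(w,z)$ the \emph{weight}
\[
W(w,z)=C_{w,\pi(z)}-\alpha(w)+\beta(z)\geq0.
\]
Note that $W(z,z)=0$. For every permutation $\sigma$,
\[
C(\pi\sigma)-C(\pi)=W(\sigma):=\sum_wW(w,\sigma(w)).
\]
The word \emph{cycle} is reserved for directed cycles of the exchange digraph with at least two vertices, which we also view as permutations. Paths have distinct vertices, while walks need not. The \emph{tolerance} of $j$ is
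\[
\Delta_j=\min\{W(\sigma):\sigma(j)\neq j\},
\]
which is the least weight of a cycle through $j$.

\medskip
\noindent\textbf{Geodesics.} A \emph{geodesic} is a path of least weight between its endpoints. Changing the potentials changes the weight of a path by a quantity which depends only on its endpoints. Geodesics and tolerances therefore do not depend on the potentials. Optimal matchings, geodesics and the cheapest cycle through a vertex are almost surely unique.

\subsection{The spanning tree}\label{sec:tree}

We begin by leaving out row $n$. In this subsection $T$ denotes a tree whose vertices are the $n$ columns and whose edges are labelled bijectively by the rows $1,\ldots,n-1$.

\begin{lem}\label{lem:basis}
Almost surely there is a unique triple $(T,(\alpha_i)_{i<n},(\beta_j)_{j\leq n})$ such that $\min_j\beta_j=0$ and \eqref{eq:dual} holds for $i<n$, with equality whenever $j$ is an endpoint of the edge $i$. Its density is
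\begin{equation}\label{eq:density}
n^{-(2n-2)}\exp\Big(-\frac1n\sum_{i<n}\sum_{j\leq n}(\alpha_i-\beta_j)_+\Big)
\end{equation}
on the set where $\alpha_i\geq\beta_j$ for both endpoints $j$ of each edge $i$. Given the triple, the other entries of the first $n-1$ rows are independent, and $C_{ij}-(\alpha_i-\beta_j)_+$ is exponential with mean $n$.
\end{lem}

The density is taken with respect to counting measure for $T$ and for the column at which $\beta$ vanishes, and Lebesgue measure for the other $2n-2$ potentials.

\begin{proof}
Consider the transportation problem in which each of the first $n-1$ rows supplies $n$ units and each column demands $n-1$. An optimal basis is a spanning tree of the bipartite graph of rows and columns. Its dual variables satisfy \eqref{eq:dual}, with equality on its $2n-2$ edges. No row can send its whole supply to one column, so every row has degree at least two, and hence exactly two. This proves existence.

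Given any such triple, root $T$ at a column $j$ and match each row to its endpoint further from $j$. This matching omits $j$ and costs
\begin{equation}\label{eq:omit}
\sum_{i<n}\alpha_i-\sum_{l\leq n}\beta_l+\beta_j.
\end{equation}
By \eqref{eq:dual} it is the optimal matching omitting $j$. These $n$ optimal matchings determine $T$, and $T$ determines the potentials. This proves uniqueness.

Finally, fix $T$ and the column at which $\beta$ vanishes. The linear map from the other potentials to the $2n-2$ entries on $T$ has determinant $\pm1$, as one sees by removing leaves. Each of these entries contributes the density $n^{-1}e^{-(\alpha_i-\beta_j)/n}$. Each other entry is constrained only by \eqref{eq:dual}, which has probability $e^{-(\alpha_i-\beta_j)_+/n}$. This gives \eqref{eq:density}, and the last assertion is the memoryless property.
\end{proof}

Now put $\alpha_n=\min_j(C_{nj}+\beta_j)$, and let $r$ be the minimising column. By \eqref{eq:omit}, $\pi$ is obtained by rooting $T$ at $r$, matching each row $i<n$ to its endpoint further from $r$, and matching row $n$ to $r$. The numbers $\alpha_i,\beta_j$ are the potentials which we use from now on.

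The rooted tree is a spanning tree of the exchange digraph, directed towards the vertex $n$. Write $p(z)$ for the parent of $z\neq n$. The \emph{tree edges} $(z,p(z))$ have weight $0$, so the tree paths to $n$ are geodesics. Borrowing the term from \cite{GS}, we call all other edges \emph{back edges}. Let $\G=(p,\alpha(\cdot),\beta(\cdot))$.

\begin{prop}\label{prop:indep}
Every back edge has weight
\begin{equation}\label{eq:weights}
W(w,z)=(\beta(z)-\alpha(w))_++E(w,z),
\end{equation}
where the $E(w,z)$ are independent exponential variables with mean $n$. The permutation $\pi$ is uniform, and $\pi$, $\G$ and the array $E$ are independent.
\end{prop}

\begin{proof}
Condition on $(T,r,\alpha,\beta)$, or equivalently on $(\pi,\G)$. Lemma~\ref{lem:basis} gives \eqref{eq:weights} for $w<n$, and the memoryless property gives it for $w=n$. Permuting the columns of $C$ preserves its law, leaves $\G$ unchanged, and composes $\pi$ with a fixed permutation. So $\pi$ is uniform given $\G$.
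\end{proof}

We extend $E$ to the tree edges by further independent variables, which play no part in $W$.

\subsection{The forest process}

The density \eqref{eq:density} has a dynamic description. At time $0$ a uniformly chosen column is born. When $a$ columns have been born, each of the others is born at rate $a/n$. A newborn column is the root of a tree with one vertex. Each ordered pair $(w,z)$ of columns, including $w=z$, has an independent Poisson clock of rate $1/n$, which starts once both are born. If this clock rings while $w$ is a root and $z$ lies in another tree, then $z$ becomes the parent of $w$. The new edge receives a uniformly chosen unused label from $[n-1]$. Other rings have no effect. The process ends with one rooted tree.

\begin{prop}\label{prop:forest}
Let $\beta_j$ be the birth time of column $j$, and let $\alpha_i$ be the time at which edge $i$ appears. The final tree, together with these times, is distributed as the triple of Lemma~\ref{lem:basis} with an independent uniform root.
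\end{prop}

\begin{proof}
Suppose that $a$ columns and $b$ edges are present, so that there are $a-b$ trees. The total jump rate is
\[
\frac{a(n-a)+a(a-b-1)}{n}=\frac{a(n-1-b)}{n}.
\]
Its integral over time is $\frac1n\sum_{i,j}(\alpha_i-\beta_j)_+$. Every rooted labelled tree, with times such that each edge appears after its endpoints, arises from exactly one history. The choice of the first column, the births, the attachments and the labels contribute the factor
\[
\frac1n\cdot\frac{(n-1)!}{n^{n-1}}\cdot\frac1{n^{n-1}}\cdot\frac1{(n-1)!}.
\]
So the density of the history is $1/n$ times \eqref{eq:density}.
\end{proof}

Let $\beta_{(1)}<\cdots<\beta_{(n)}$ be the ordered birth times. Put
\[
t_0=\beta_{(n/2)},\qquad t^*=\beta_{(9n/10)},\qquad \Lambda(t)=\frac1n\sum_j(t-\beta_j)_+.
\]
The \emph{logistic law} has distribution function $e^y/(1+e^y)$.

\begin{lem}\label{lem:birth}
W.o.p.\ we have $\beta_{(n)}\leq\frac12\log^2n$ and $\Lambda(t^*)\leq\log 11$, and for every $1$-Lipschitz function $f$ the average $\frac1n\sum_jf(\beta_j-t_0)$ is within $n^{-1/3}$ of the logistic mean of $f$. In particular,
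\begin{equation}\label{eq:Lambda}
\sup_t\big|\Lambda(t)-\log(1+e^{t-t_0})\big|\leq n^{-1/3}.
\end{equation}
\end{lem}

\begin{proof}
The increments $\beta_{(a+1)}-\beta_{(a)}$ are independent exponential variables with means $\frac1a+\frac1{n-a}$. By Bernstein's inequality, w.o.p.\ we have, for all $a$,
\[
\beta_{(a)}-t_0=\log\frac{a}{n+1-a}+O\bigg(\frac{\log^{3/2}n}{\sqrt{\min(a,n+1-a)}}\bigg).
\]
This bounds $\beta_{(n)}$, and averaging over $a$ gives the claim about $f$. Taking $f(y)=(t-t_0-y)_+$ gives \eqref{eq:Lambda}. Since $t^*-t_0=\log9+o(1)$, we get $\Lambda(t^*)=\log10+o(1)$.
\end{proof}

\section{Back edges on the tree}\label{sec:back}

We first show that the tree resembles the graph of a random mapping. We then set aside some very cheap back edges and use them to close tree paths into cycles.

\subsection{The geometry of the tree}

Call a vertex $z$ \emph{early} if $\beta(z)\leq t^*$, and \emph{slow} if $\alpha(z)\geq t^*$. There are $9n/10$ early vertices. By \eqref{eq:weights}, a back edge from a slow vertex $w$ to an early vertex $z$ has weight exactly $E(w,z)$.

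\begin{prop}\label{prop:geometry}
W.o.p.\ the following hold.
\begin{itemize}
\item[(i)] All the potentials lie in $[0,\log^2n]$.
\item[(ii)] For every vertex $z$ and every $s\geq1$, the number of vertices which reach $z$ along at most $s$ tree edges is $\tO(s^2)$.
\item[(iii)] Every tree path with $\log^5n$ vertices contains a slow vertex. Every path with $\log^5n$ vertices and weight at most $\log n$ contains an early vertex.
\item[(iv)] For every set $S$, the tree paths from $S$ to the root cover $\tO(\sqrt{n|S|})$ vertices.
\end{itemize}
\end{prop}

\begin{proof}
An event is at most $n$ times as likely for the root $r$ as for a uniform root. So we may work with the forest process, identifying vertices with columns. We condition on birth times which satisfy Lemma~\ref{lem:birth}.

After the last birth, the number of trees falls from $b+1$ to $b$ at rate $b$. Hence w.o.p.\ the process ends by time $\log^2n$. Also $\alpha_n\leq\beta_{(n)}+\min_jC_{nj}$, and this minimum is exponential with mean $1$. This proves (i).

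Let $A_w$ be the time of the first ring among the clocks $(w,\cdot)$, and let $(w,\phi(w))$ be the clock which rings then. The pairs $(A_w,\phi(w))$ are independent. At time $A_w$ the column $w$ is a root, so $p(w)=\phi(w)$ and $\alpha(w)=A_w$ unless $\phi(w)$ then lies in the tree of $w$. Rings from a root into its own tree occur at total rate at most $1$. So w.o.p.\ there is a set $\mathcal E$ of at most $3\log^2n$ vertices, containing the final root, such that
\[
p(w)=\phi(w)\quad\text{and}\quad\alpha(w)=A_w\qquad\text{for all }w\notin\mathcal E.
\]

We use two properties of $\phi$. First,
\begin{equation}\label{eq:upper}
\pr[\phi(w)=z]\leq\frac1n\E[A_w-\beta_w]\leq\frac{\beta_{(n)}+1}{n}\leq\frac{\log^2n}{n}.
\end{equation}
Second, $\pr[A_w\geq t^*]\geq e^{-\Lambda(t^*)}\geq1/11$, and given $A_w$ the column $\phi(w)$ is uniform among those already born. Call $w$ \emph{special} if $A_w\geq t^*$ and $\phi(w)$ is early. Each $w$ is special with probability at least $1/13$, and given this $\phi(w)$ is uniform among the early columns. In the next two paragraphs $m=\log^2n$.

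For (ii), let $Y$ be the number of vertices which reach $z$ within $s$ steps of $\phi$. Then $\E[(Y/n)^m]$ is the probability that $m$ independent uniform vertices all do so. Reveal their trajectories in turn, for at most $s$ steps each. Each trajectory must meet the set formed by $z$ and the earlier trajectories. By \eqref{eq:upper}, this has conditional probability at most $(s+1)(1+m(s+1))\log^2n/n$. Thus $\E[Y^m]\leq(6ms^2\log^2n)^m$, and Markov's inequality gives $Y=\tO(s^2)$ w.o.p. A vertex which reaches $z$ within $s$ steps of $p$ reaches $\mathcal E\cup\{z\}$ within $s$ steps of $\phi$. A union bound over $z$ and $s\leq n$ proves (ii).

For (iii), note that a path with $\log^5n$ vertices has $m+1$ consecutive vertices outside $\mathcal E$. The probability that some trajectory of $\phi$ starts with $m$ distinct vertices, none of them special, is at most $n(12/13)^m$. This proves the first claim. For the second, put $\overline W(w,z)=E(w,z)\mathbf 1_{\{\phi(w)\neq z\}}$, so that $W(w,z)\geq\overline W(w,z)$ for $w\notin\mathcal E$. If $w$ is not early then $A_w>t^*$, and so
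\[
\sum_{z\text{ not early}}\E\big[e^{-\overline W(w,z)}\big]\leq\pr[\phi(w)\text{ is not early}]+\frac{n/10}{n+1}\leq\frac15.
\]
The rows of $\overline W$ are independent. So the expected number of paths with $m$ edges, no early vertex and $\overline W$-weight at most $\log n$ is at most $n\cdot e^{\log n}5^{-m}$. This proves (iii).

For (iv), let $|S|=s\geq1$, and now put $m=\sqrt{ns}\log n$, which we may assume is less than $n$. Follow $\phi$ from each element of $S$ in turn, stopping on reaching a vertex whose image has been revealed. Each step reveals the image of a new vertex. The images revealed at special vertices are independent and uniform among the early columns. Each repeated value among them ends a trajectory, so there are at most $s$ repeats. The probability that there are $m$ steps, of which fewer than $m'=m/20$ are special, is at most $e^{-cm}$. The probability that $m'$ uniform values contain at most $s$ repeats is at most
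\[
\pr\big[\mathrm{Bin}(m'/2,\,m'/(4n))\leq s\big]\leq e^{-cm^2/n},
\]
since each value in the second half is a repeat with conditional probability at least $(m'/2-s)/n$, as long as there have been at most $s$ repeats. So the trajectories from $S$ cover $m$ vertices with probability at most $2e^{-cs\log^2n}$. This allows a union bound over the at most $n^s$ choices of $S$, and over $s$. Finally, the tree paths from $S$ lie within the trajectories of $\phi$ from $S$ and from the parents of the vertices of $\mathcal E$.
\end{proof}

\begin{cor}\label{cor:geodesic}
W.o.p., for every $z$ and $s\geq1$, there are $\tO(s^2)$ vertices joined to $z$, in either direction, by a geodesic with at most $s$ edges.
\end{cor}

\begin{proof}
For geodesics ending at $n$ this is Proposition~\ref{prop:geometry}(ii). Geodesics do not depend on the potentials, so permuting the rows extends it to every endpoint. Transposing $C$ preserves its law and reverses all geodesics, which gives the other direction.
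\end{proof}

\subsection{Setting aside cheap back edges}

We fix the parameters
\[
\gamma=10^{-3},\qquad\eta=n^{-\gamma},\qquad h=n^{3\gamma},\qquad B=n^{11\gamma},\qquad\kappa=\log^3n.
\]
Let $E',E^1,\ldots,E^\kappa$ be independent copies of the array $E$, independent of $(\pi,\G)$. We may realise $E$ as the entrywise minimum
\[
E=\min\Big\{\frac{E'}{1-\eta},\ \frac{\kappa E^1}{\eta},\ \ldots,\ \frac{\kappa E^\kappa}{\eta}\Big\}.
\]
Let $C'$ be the cost matrix built from $(\pi,\G,E')$. A prime marks a quantity computed from $C'$. The matrices $C$ and $C'$ have the same law, the same optimal permutation, the same tree and the same potentials, and
\begin{equation}\label{eq:compare}
W\leq W'/(1-\eta).
\end{equation}

An edge $(w,z)$ from a slow vertex to an early vertex has \emph{colour} $t$ if $E^t(w,z)\leq\eta^2/\kappa$. An edge may have several colours. Every coloured edge has $W(w,z)\leq\eta$. Given $(\pi,\G,E')$, each such edge has each colour independently, with probability
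\[
q=1-e^{-\eta^2/(\kappa n)}=n^{-1-2\gamma+o(1)}.
\]

\subsection{Constructing the cycles}

In this subsection we condition on $(\G,E')$, and assume that the conclusions of Proposition~\ref{prop:geometry} and Corollary~\ref{cor:geodesic} hold for $C'$. Only the colours are random.

A vertex $z$ is \emph{deep} if its tree path to the root has at least $h$ edges. Its \emph{stem} is then $\{z,p(z),\ldots,p^h(z)\}$. All but $n^{6\gamma+o(1)}$ vertices are deep. Each stem contains $n^{3\gamma-o(1)}$ slow vertices. Each vertex lies on at most $n^{6\gamma+o(1)}$ stems, so each stem meets at most $n^{9\gamma+o(1)}$ others.

\begin{lem}\label{lem:link}
Let $R=1+2/\gamma$. Let $j$ be deep, let $Z$ be a set of at most $n^{2/3}$ vertices which avoids the stem of $j$, and let $Y$ be a set of at least $n^{10\gamma}$ early vertices. Fix any $R$ colours. W.o.p.\ there is a walk from $j$ to $Y$ made of at most $Rh$ tree edges and at most $R$ edges with these colours, all of whose vertices except possibly the last lie outside $Z$.
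\end{lem}

\begin{proof}
Call the colours $1,\ldots,R$. Let $H$ be the set of early deep vertices whose stems avoid $Z$, so that $|H|\geq4n/5$. Put $s_t=\min(n^{t\gamma/2},n^{1-10\gamma})$ and $S_0=\{j\}$. For $1\leq t<R$ we construct a set $S_t\subset H$ of $s_t$ vertices with disjoint stems, each of which receives an edge of colour $t$ from the stem of a vertex in $S_{t-1}$.

The stems of $S_{t-1}$ contain $s_{t-1}n^{3\gamma-o(1)}$ slow vertices. So the vertices of $H$ receive such an edge independently, each with probability at least $s_{t-1}n^{\gamma-1-o(1)}$. Scan $H$ and select the vertices which do, skipping any whose stem meets that of a selected vertex. Stop when $s_t$ have been selected. At most $s_tn^{9\gamma+o(1)}=o(n)$ vertices are skipped, so at least $n/2$ trials are available. By the Chernoff bound, the scan succeeds w.o.p.

The stems of $S_{R-1}$ contain $n^{1-7\gamma-o(1)}$ slow vertices. The number of edges of colour $R$ from them to $Y$ is binomial with mean at least $n^{\gamma-o(1)}$, so w.o.p.\ there is one. Tracing the construction backwards gives the walk.
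\end{proof}

To return to $j$ we use a geodesic. Define
\[
D_j=\min\{\text{weight of a geodesic which has exactly $B$ edges and ends at $j$}\},
\]
with $\min\emptyset=\infty$. Call $j$ \emph{regular} if it is deep and $D_j'\leq\log n$. For regular $j$, choose a geodesic $I_j$ of $C'$ which attains $D'_j$. The \emph{territory} of $j$ is the union of $I_j$ and the stem of $j$. It has at most $2B$ vertices. By Proposition~\ref{prop:geometry}(ii) and Corollary~\ref{cor:geodesic},
\begin{equation}\label{eq:load}
\text{each vertex lies in $\tO(B^2)$ territories.}
\end{equation}

We reserve colours $1$ to $4$ for Lemma~\ref{lem:reservoir}.

\begin{prop}\label{prop:cycles}
Let $\mathcal J$ be a set of at most $\log^2n$ regular vertices with disjoint territories. Let $Z$ be a set of at most $n^{3/5}$ vertices which avoids these territories. Suppose that $\mathcal J$ and $Z$ are chosen independently of the unreserved colours. W.o.p.\ there are vertex-disjoint cycles $(\theta_j)_{j\in\mathcal J}$ avoiding $Z$, such that $\theta_j$ passes through $j$, has at most $2B$ vertices, and satisfies
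\[
W(\theta_j)\leq D'_j+n^{-\gamma/2}.
\]
\end{prop}

\begin{proof}
Treat the vertices $j\in\mathcal J$ in turn, with $R$ new colours for each. By Proposition~\ref{prop:geometry}(iii), the set $Y$ of early vertices of $I_j\setminus\{j\}$ has at least $n^{10\gamma}$ elements. Apply Lemma~\ref{lem:link}, forbidding $Z$, the territories of the other vertices of $\mathcal J$, and the cycles already built. Continue the resulting walk along $I_j$ to $j$. This closed walk has at most $R(h+1)+B\leq2B$ edges. By \eqref{eq:compare}, its weight is at most $R\eta+D_j'/(1-\eta)\leq D_j'+n^{-\gamma/2}$. It contains a cycle through $j$, and weights are non-negative.
\end{proof}

We shall also need many nearly free cycles, to choose from in the last step of the patching.

\begin{lem}\label{lem:reservoir}
Let $B\leq m\leq n^{1/8}$, and fix two colours. W.h.p.\ there are $m^{3/2}$ vertex-disjoint cycles, each made of tree edges and one edge of each of these colours, and each of even length between $m$ and $2m+2$. Each has weight at most $2\eta$.
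\end{lem}

\begin{proof}
A \emph{segment} is a tree path from an early vertex to a slow vertex, with between $m/2$ and $m$ edges. By Proposition~\ref{prop:geometry}(ii) and (iii), there are $n^{1-o(1)}m$ segments. Keep only those whose length has the more common parity, and let $N\leq nm$ be their number. Each vertex lies on $\tO(m^3)$ segments, so each segment meets $\tO(m^4)$ others.

Take an ordered pair of disjoint segments, from $z_1$ to $w_1$ and from $z_2$ to $w_2$. Call it \emph{closed} if $(w_1,z_2)$ has the first colour and $(w_2,z_1)$ has the second. A closed pair gives a cycle of the required kind. The expected number of closed pairs is
\[
\mu=(1+o(1))N^2q^2=m^2n^{-4\gamma+o(1)},
\]
so that $m^{3/2}=o(\mu)$ and $\mu\leq m^2$.

Condition on one pair being closed. The expected number of other closed pairs which share a coloured edge with it is $\tO(m^3q)$. The expected number which share a vertex but no coloured edge is $\tO(m^4Nq^2)$. Both are $\tO(m^5/n)$. So the expected number of intersections between distinct closed pairs is $\tO(m^7/n)=o(1)$, and the number of closed pairs has variance at most $\mu+o(1)$. Chebyshev's inequality completes the proof.
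\end{proof}

\section{The limit of the tolerances}\label{sec:tol}

\subsection{Bounds for a single row}

\begin{lem}\label{lem:row}
\begin{itemize}
\item[(i)] W.o.p., uniformly in $0\leq x\leq\log n$,
\[
\pr[\Delta_n>x\mid\text{the first $n-1$ rows}]=g(x)+O(n^{-1/3}).
\]
\item[(ii)] For each $j$, with probability at least $1-n^{-c}$ we have $D_j\leq\Delta_j\leq\log n$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:omit}, $\Delta_n$ is the difference between the two smallest of the numbers $C_{nj}+\beta_j$. Decomposing according to the smallest, the probability in (i) equals
\[
e^{x/n}\cdot\frac1n\sum_j\int_{\beta_j}^\infty e^{-\Lambda(t+x)}\dd t.
\]
The function $y\mapsto\int_y^\infty(1+e^{t+x})^{-1}\dd t$ is $1$-Lipschitz. So by Lemma~\ref{lem:birth} this expression is, up to an error $O(n^{-1/3})$,
\[
\int_{-\infty}^\infty\frac{e^t}{1+e^t}\cdot\frac{\dd t}{1+e^{t+x}}=\int_0^\infty\frac{\dd s}{(1+s)(1+se^x)}=g(x).
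\]

For (ii), note first that $\pr[\Delta_n>\log n]\leq n^{-c}$ by (i). The cheapest cycle through $n$ consists of a back edge $(n,z)$ followed by the tree path from $z$. Suppose that it has at most $B$ edges and weight at most $\log n$. Then $E(n,z)\leq\log n$ for one of the $\tO(B^2)$ vertices $z$ within $B$ tree edges of the root, which has probability $\tO(B^2/n)$. By symmetry between the rows, it follows that with probability at least $1-n^{-c}$ the cheapest cycle through $j$ has weight at most $\log n$ and more than $B$ edges. Its last $B$ edges before $j$ form a geodesic, since otherwise there would be a cheaper closed walk through $j$. Hence $D_j\leq\Delta_j$.
\end{proof}

\subsection{The empirical distribution}

Let $F(x)=\frac1n\#\{j:\Delta_j>x\}$, and let $J$ be a uniform vertex independent of everything else.

\begin{prop}\label{prop:empirical}
With probability at least $1-n^{-c}$,
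\[
|D_J-\Delta_J|\leq n^{-c},\qquad|D'_J-\Delta_J|\leq n^{-c},\qquad\sup_x|F(x)-g(x)|\leq n^{-c}.
\]
\end{prop}

\begin{proof}
Let $\widehat C$ be obtained from $C$ by resampling row $n$, and mark quantities computed from it with a hat. Its optimal permutation is obtained by rooting the same tree $T$ at another column $\widehat r$. Let $Z$ be the vertex set of the tree path from the vertex with column $\widehat r$ to the vertex $n$. The two optimal permutations agree outside $Z$. So a cycle which avoids $Z$ is also a cycle for $\widehat C$, with the same weight.

The set $Z$ is independent of the colours, and $|Z|=\tO(\sqrt n)$ w.o.p.\ by Proposition~\ref{prop:geometry}(iv). By Lemma~\ref{lem:row}(ii) applied to $C'$, and by \eqref{eq:load}, with probability at least $1-n^{-c}$ the vertex $J$ is regular and its territory avoids $Z$. Proposition~\ref{prop:cycles} and Lemma~\ref{lem:row}(ii) now show that, with probability at least $1-n^{-c}$,
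\begin{equation}\label{eq:sandwich}
D_J\leq\Delta_J\leq D'_J+n^{-\gamma/2},\qquad\widehat\Delta_J\leq D'_J+n^{-\gamma/2},
\end{equation}
and all four variables are at most $\log n$.

The variables $D_J$ and $D'_J$ have the same law, and so do $\Delta_J$ and $\widehat\Delta_J$. Truncate all four at $\log n$. By the first chain in \eqref{eq:sandwich}, their means are then within $n^{-c}$ of each other. So each inequality in \eqref{eq:sandwich} is an equality up to an error $n^{-c}$ in $L^1$. By Markov's inequality there is $\veps=n^{-c}$ such that, with probability at least $1-\veps$, the four variables are within $\veps$ of each other. This proves the first two claims.

Fix $0\leq x\leq\log n$. By symmetry and Lemma~\ref{lem:row}(i), $\E[F(x)]=g(x)+O(n^{-1/3})$. Since $F$ is invariant under permutations of the rows,
\[
\E[F(x)^2]=\E\big[F(x)\mathbf 1_{\{\Delta_n>x\}}\big]\leq\E\big[\widehat F(x-\veps)\mathbf 1_{\{\Delta_n>x\}}\big]+\veps.
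\]
Given the first $n-1$ rows, $\widehat F$ and $\Delta_n$ are independent. By Lemma~\ref{lem:row}(i), the right-hand side is therefore at most $g(x-\veps)g(x)+\veps+O(n^{-1/3})$. As $g$ is Lipschitz, $F(x)$ has variance at most $n^{-c}$. Apply Chebyshev's inequality on a grid in $[0,\log n]$ whose mesh is a sufficiently small negative power of $n$. The last claim follows because $F$ and $g$ are decreasing and $g(\log n)\leq n^{-1/2}$.
\end{proof}

\section{Convergence of the gap}\label{sec:proof}

For $K\geq0$, let $V_K$ be the set of vertices on subtours of $\pi$ of length at most $K$, and put
\[
S_K=\sum_{\Gamma:\,|\Gamma|\leq K}\ \min_{j\in\Gamma}\Delta_j,
\]
where $\Gamma$ ranges over the subtours of $\pi$. The numbers of cycles of lengths $1,\ldots,K$ in a uniform permutation converge jointly to $N_1,\ldots,N_K$ (see, for example, \cite{AT}). Given these numbers, the vertices on the cycles form a uniform sample, and it is independent of the tolerances by Proposition~\ref{prop:indep}. So Proposition~\ref{prop:empirical} gives, for fixed $k\leq K$,
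\begin{equation}\label{eq:SK}
S_K-S_k\cv\sum_{k<\ell\leq K}\ \sum_{i=1}^{N_\ell}M_{\ell,i}.
\end{equation}
We now show that $S_K$ approximates the gap from below and from above, and then pass to general costs.

\subsection{The tolerances add up}

\begin{prop}\label{prop:lower}
Fix $K$. W.h.p., every permutation $\sigma$ satisfies
\[
W(\sigma)\geq\sum_{j\in V_K:\,\sigma(j)\neq j}\Delta_j-o(1).
\]
\end{prop}

\begin{proof}
The set $V_K$ is a uniform sample of tight size, independent of the weights. By Corollary~\ref{cor:geodesic}, w.h.p.\ no two of its vertices are joined by a geodesic with fewer than $B$ edges. By Lemma~\ref{lem:row} and Proposition~\ref{prop:empirical}, w.h.p.\ $D_j\leq\Delta_j\leq D_j+n^{-c}$ for all $j\in V_K$.

For each $j\in V_K$ moved by $\sigma$, follow $\sigma$ backwards from $j$ until it next visits $V_K$, say at $i$. The sets of edges traversed are disjoint for different $j$. If $i=j$, these edges form a cycle through $j$, of weight at least $\Delta_j\geq D_j$. Otherwise their weight is at least that of the geodesic from $i$ to $j$. The last $B$ edges of this geodesic already weigh at least $D_j$. Summing over $j$ proves the claim.
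\end{proof}

\subsection{Patching the subtours}

Boccara \cite{Boccara} proved the following formula. If a permutation $\rho$ of $s$ points has cycle lengths $\lambda_1,\ldots,\lambda_b$, and $\theta$ is a uniform cyclic permutation of these points, then
\[
\pr[\rho\theta\text{ is cyclic}]=\int_0^1\prod_{i=1}^b\big(t^{\lambda_i}-(t-1)^{\lambda_i}\big)\dd t.
\]
If $\rho$ is even, the integrand is symmetric about $1/2$. For $t\geq1/2$, its $i$-th factor is at least $t^{\lambda_i}-(1-t)^{\lambda_i}\geq(2t-1)^{\lambda_i}$. Hence
\begin{equation}\label{eq:boccara}
\pr[\rho\theta\text{ is cyclic}]\geq\frac1{s+1}\qquad\text{for every even }\rho.
\end{equation}

\begin{prop}\label{prop:upper}
\begin{itemize}
\item[(i)] For fixed $k$, w.h.p.\ there is $\sigma$ such that $\pi\sigma$ has no subtour of length at most $k$ and $W(\sigma)\leq S_k+o(1)$.
\item[(ii)] For fixed $K\geq1$ and $\veps>0$, with probability at least $1-4/(K\veps)-o(1)$ there is $\sigma$ such that $\pi\sigma$ is a tour and $W(\sigma)\leq S_K+\veps$.
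\end{itemize}
\end{prop}

\begin{proof}
Put $L=n^{1-25\gamma}$ and $m=n^{26\gamma}$. We first remove the subtours of length at most $L$, which we call \emph{short}, and then merge all the others with a single cycle.

We expose $\pi$ gradually. Write $\pi=\psi^{-1}\pi_0\psi$, where $\pi_0$ is a canonical permutation with the cycle type of $\pi$, and $\psi$ is an independent uniform bijection from vertices to \emph{positions}. Both are independent of $\G$, $E'$ and the colours. Reveal $\pi_0$, which w.h.p.\ has at most $\log^2n$ subtours.

\medskip
\noindent\textbf{The reservoir.} Apply Lemma~\ref{lem:reservoir} twice, with the reserved colours. With parameter $B$ it gives a cycle $\theta_0$ of even length at most $2B+2$. With parameter $m$ it gives $m^{3/2}$ disjoint cycles. Discard those which meet $\theta_0$, and call the rest the \emph{reservoir}. It has at least $m^{3/2}/2$ cycles, and together with $\theta_0$ it covers at most $n^{1/10}$ vertices.

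\medskip
\noindent\textbf{Choosing a target on each short subtour.} On each short subtour of $\pi_0$, of length $\ell$ say, fix $\min(\ell,\log^2n)$ positions. Reveal the vertices at these positions and call them \emph{candidates}. They form a uniform sample of size at most $\log^4n$. By Lemma~\ref{lem:row}, Proposition~\ref{prop:empirical} and \eqref{eq:load}, the following hold w.h.p. Every candidate $j$ is regular and satisfies $\Delta_j\leq\log n$ and $|D'_j-\Delta_j|\leq n^{-c}$. The territories of the candidates are disjoint from each other, from $\theta_0$ and from the reservoir.

On each short subtour, let the \emph{target} be a candidate which minimises $D'_j$. Apply Proposition~\ref{prop:cycles} to the targets, with $Z$ consisting of the other candidates, $\theta_0$ and the reservoir. Let $\sigma_1$ be the product of the resulting cycles $\theta_j$. Then w.h.p.
\[
W(\sigma_1)\leq S_K+\sum_{\Gamma:\,K<|\Gamma|\leq L}\ \min_{j\text{ a candidate on }\Gamma}(\Delta_j\wedge\log n)+o(1).
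\]
To bound the last sum, fix weights for which $\sup|F-g|\leq n^{-c}$. We have $g(x)=e^{-x/2}(x/2)/\sinh(x/2)\leq e^{-x/2}$ for $x>0$. So the minimum over a sample of $s\leq\log^2n$ vertices has mean at most
\[
\int_0^{\log n}F(x)^s\dd x\leq\frac2s+n^{-c}.
\]
The expected number of subtours of length $\ell$ is $1/\ell$. The sum therefore has mean at most
\[
\sum_{K<\ell\leq n}\frac{2}{\ell\min(\ell,\log^2n)}+o(1)\leq\frac2K+o(1).
\]
By Markov's inequality,
\begin{equation}\label{eq:sigma1}
\pr[W(\sigma_1)>S_K+2\veps/3]\leq\frac4{K\veps}+o(1).
\end{equation}

\medskip
\noindent\textbf{No short subtour remains.} Let $Q$ be the set of vertices of $\sigma_1$ and $\theta_0$ other than the targets. It contains no candidate, and $|Q|\leq n^{12\gamma}$. The positions of the vertices other than the candidates have not been used so far, so they are uniform among the positions not yet revealed. Reveal those of $Q$. The probability that a vertex of $Q$ lies on a short subtour of $\pi$ is $O(|Q|L\log^2n/n)=o(1)$. The probability that one lies within $L$ steps of another along $\pi$ is $O(|Q|^2L/n)=o(1)$. Assume that neither happens.

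Let $\sigma$ be the product of any subfamily of $\theta_0$ and the $\theta_j$. We claim that every subtour of $\pi\sigma$ which contains a vertex $z$ moved by $\sigma$ has length at least $L$. If $\sigma(z)\in Q$, then the subtour continues through the $L$ vertices which follow $\sigma(z)$ along $\pi$. Otherwise $\sigma(z)$ is a target $j$, which is the only moved vertex on its subtour of $\pi$. The subtour of $\pi\sigma$ then runs round to $j$, and $\sigma(j)\in Q$, so we are in the first case. This proves the claim. All other subtours of $\pi\sigma$ are subtours of $\pi$ which $\sigma$ does not touch.

Using only the cycles $\theta_j$ whose targets lie in $V_k$ now proves (i). For (ii), note that $\theta_0$ is an odd permutation. So one of $\pi\sigma_1$ and $\pi\sigma_1\theta_0$ has an even number of subtours. Call it $\rho$. All its subtours have length at least $L$, and its action on positions has been revealed.

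\medskip
\noindent\textbf{The last cycle.} Reveal the positions of the reservoir cycles one at a time. Let $\theta$ be the current cycle, and let $S$ be its vertex set, so that $|S|$ is even and $m\leq|S|\leq2m+2$. Only $o(L)$ positions have been revealed. So the conditional probability that $S$ misses some subtour of $\rho$ is at most
\[
\frac nL\Big(1-\frac{L}{2n}\Big)^m=o(1).
\]
Suppose that $S$ meets every subtour, and let $\rho_S$ be the first-return map of $\rho$ to $S$. Then $\rho\theta$ is a tour exactly when $\rho_S\theta$ is cyclic on $S$. The permutation $\rho_S$ has an even number of cycles on an even number of points, so it is even. Given the set of positions of $S$, the cycle $\theta$ acts on them as a uniform cyclic permutation. By \eqref{eq:boccara}, $\rho\theta$ is a tour with conditional probability at least $1/(5m)$.

There are at least $m^{3/2}/2$ trials, so w.h.p.\ one succeeds. The cycles used are disjoint, and $\theta_0$ and $\theta$ add at most $4\eta$ to the weight. Together with \eqref{eq:sigma1}, this proves (ii).
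\end{proof}

\subsection{General costs}\label{sec:general}

Let $X$ be as in Theorem~\ref{thm:main}. The quantile function of its entries is $t+O(t^2)$ as $t\downarrow0$. So we may couple $X$ with $C$ by $nX_{ij}=u(C_{ij})$, where $u$ is non-decreasing and
\begin{equation}\label{eq:u}
u(x)=x+O(x^2/n)\qquad\text{for }0\leq x\leq2\sqrt n.
\end{equation}
We keep $\pi$ and $W$ as defined from $C$. Put
\[
U(\rho)=\sum_inX_{i\rho(i)},\qquad W_X(\sigma)=U(\pi\sigma)-U(\pi).
\]

\begin{lem}\label{lem:transfer}
W.h.p., every permutation $\sigma$ with $\min(W(\sigma),W_X(\sigma))\leq\log n$ satisfies $|W_X(\sigma)-W(\sigma)|\leq n^{-1/5}$.
\end{lem}

\begin{proof}
Each entry of $C$ has the form $y+w$, where $w$ is its weight and $y$ is a difference of potentials. By Proposition~\ref{prop:geometry}(i), $|y|\leq\log^2n$. By \eqref{eq:u} and monotonicity,
\[
u(y+w)\geq y+\tfrac12\min(w,\sqrt n)-\tO(1/n).
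\]
Along any permutation the terms $y$ sum to $C(\pi)$. Also $U(\pi)\leq C(\pi)+\tO(1)$. Hence
\[
W_X(\sigma)\geq\frac12\sum_z\min\big(W(z,\sigma(z)),\sqrt n\big)-\tO(1).
\]
So the hypothesis implies that $W(\sigma)=\tO(1)$. In particular, all entries of $C$ used by $\pi$ or $\pi\sigma$ are $\tO(1)$.

By \eqref{eq:weights} and Markov's inequality, w.h.p.\ the exchange digraph has at most $\sqrt n\log n$ back edges of weight at most $n^{-1/2}$. The permutation $\sigma$ uses $\tO(\sqrt n)$ heavier edges, so it uses $\tO(\sqrt n)$ back edges in all. Every cycle contains a back edge, so every vertex moved by $\sigma$ lies on the tree path from the head of one of them. By Proposition~\ref{prop:geometry}(iv), $\sigma$ moves $\tO(n^{3/4})$ vertices. By \eqref{eq:u}, each contributes $\tO(1/n)$ to $W_X(\sigma)-W(\sigma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Now $\AP_k$, $\HK$ and $\TSP$ refer to $X$. For fixed $K$, the sum $\sum_{j\in V_K}\Delta_j$ is tight. So by Lemma~\ref{lem:transfer}, Propositions~\ref{prop:lower} and~\ref{prop:upper} remain true with $W_X$ in place of $W$, up to an additive $o(1)$.

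If $\pi\sigma$ has no subtour of length at most $k$, then $\sigma$ moves a vertex of every such subtour of $\pi$. Propositions~\ref{prop:lower} and~\ref{prop:upper}(i) therefore give
\begin{equation}\label{eq:APk}
n\AP_k=U(\pi)+S_k+o_{\pr}(1).
\end{equation}

Next, let $x$ be feasible for the Held--Karp problem. By Birkhoff's theorem, $x$ is the mean of the permutation matrix of $\pi\sigma$ for some random $\sigma$. Let $\Gamma$ be a subtour of $\pi$ with $|\Gamma|\leq K<n$. If $j\in\Gamma$ and $\pi\sigma(j)\notin\Gamma$, then $\sigma$ moves $j$. So the constraint for $\Gamma$ shows that $\sigma$ moves at least one vertex of $\Gamma$ on average. Averaging Proposition~\ref{prop:lower} over $\sigma$ gives
\[
U(\pi)+S_K-o_{\pr}(1)\leq n\HK\leq n\TSP.
\]
On the other hand, Proposition~\ref{prop:upper}(ii) gives, for every $\veps>0$,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\pr\big[n\TSP>U(\pi)+S_K+\veps\big]=0.
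\]
The last two displays show that $n(\TSP-\HK)\to0$ in probability. With \eqref{eq:APk}, they also show that
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\pr\big[|n(\TSP-\AP_k)-(S_K-S_k)|>\veps\big]=0.
\]
The limit in \eqref{eq:SK} increases to $\Xi_k$ as $K\to\infty$, and $\Xi_k$ is finite by Proposition~\ref{prop:limit} below. Hence $n(\TSP-\AP_k)\cv\Xi_k$. \qed

\section{Further properties of the limit}\label{sec:further}

\begin{prop}\label{prop:limit}
The variable $\Xi_k$ is the sum of the points of a Poisson process on $(0,\infty)$ whose intensity gives mass $\sum_{\ell>k}g(x)^\ell/\ell$ to $(x,\infty)$. It is infinitely divisible, and almost surely positive and finite. Moreover,
\[
\E[\Xi_0]=\int_0^\infty\log\frac{e^x-1}{e^x-1-x}\dd x,\qquad\E[\Xi_1]=\E[\Xi_0]-\frac{\pi^2}{6}.
\]
\end{prop}

\begin{proof}
For each $\ell$, the points $(M_{\ell,i})_{i\leq N_\ell}$ form a Poisson process which gives mass $g(x)^\ell/\ell$ to $(x,\infty)$, and these processes are independent. Since $\sum_\ell1/\ell=\infty$, there are infinitely many points, so $\Xi_k>0$. Since $g(x)\leq e^{-x/2}$,
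\[
\E[\Xi_k]=\sum_{\ell>k}\frac1\ell\int_0^\infty g(x)^\ell\dd x\leq\sum_{\ell>k}\frac2{\ell^2}<\infty.
\]
The formulas follow from $\sum_{\ell\geq1}g^\ell/\ell=-\log(1-g)$ and $\int_0^\infty g(x)\dd x=\pi^2/6$.
\end{proof}

Numerically, $\E[\Xi_0]\approx2.84$ and $\E[\Xi_1]\approx1.19$. Theorem~\ref{thm:main} and Proposition~\ref{prop:limit} show that, for any $\omega(n)\to\infty$, with high probability
\[
\frac1{\omega(n)\,n}\leq\TSP-\AP\leq\frac{\omega(n)}n.
\]
By Fatou's lemma they also give $\liminf n\E[\TSP-\AP]\geq\E[\Xi_0]$, which makes the constant in the lower bound of Theorem~\ref{thm:FS} explicit. We expect equality for uniform and exponential costs. This would require uniform integrability, which we leave open.

\begin{thebibliography}{99}

\bibitem{Aldous} D.~Aldous. The $\zeta(2)$ limit in the random assignment problem. \emph{Random Structures Algorithms}, 18:381--418, 2001.

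\bibitem{AT} R.~Arratia and S.~Tavar\'e. The cycle structure of random permutations. \emph{Ann. Probab.}, 20:1567--1591, 1992.

\bibitem{Boccara} G.~Boccara. Nombre de repr\'esentations d'une permutation comme produit de deux cycles de longueurs donn\'ees. \emph{Discrete Math.}, 29:105--134, 1980.

\bibitem{DF} M.~E. Dyer and A.~M. Frieze. On patching algorithms for random asymmetric travelling salesman problems. \emph{Math. Programming}, 46:361--378, 1990.

\bibitem{DFM} M.~E. Dyer, A.~M. Frieze and C.~J.~H. McDiarmid. On linear programs with random costs. \emph{Math. Programming}, 35:3--16, 1986.

\bibitem{FS} A.~Frieze and G.~B. Sorkin. The probabilistic relationship between the assignment and asymmetric traveling salesman problems. \emph{SIAM J. Comput.}, 36:1435--1452, 2007.

\bibitem{GS} C.~Goldschmidt and R.~Stephenson. The scaling limit of a critical random directed graph. arXiv:1905.05397, 2019.

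\bibitem{HK} M.~Held and R.~M. Karp. The traveling-salesman problem and minimum spanning trees. \emph{Oper. Res.}, 18:1138--1162, 1970.

\bibitem{Karp} R.~M. Karp. A patching algorithm for the nonsymmetric traveling-salesman problem. \emph{SIAM J. Comput.}, 8:561--573, 1979.

\bibitem{Karp2} R.~M. Karp. An upper bound on the expected cost of an optimal assignment. In \emph{Discrete Algorithms and Complexity}, pages 1--4. Academic Press, 1987.

\bibitem{KS} R.~M. Karp and J.~M. Steele. Probabilistic analysis of heuristics. In \emph{The Traveling Salesman Problem}, pages 181--205. Wiley, 1985.

\bibitem{LW} S.~Linusson and J.~W\"astlund. A proof of Parisi's conjecture on the random assignment problem. \emph{Probab. Theory Related Fields}, 128:419--440, 2004.

\bibitem{NPS} C.~Nair, B.~Prabhakar and M.~Sharma. Proofs of the Parisi and Coppersmith--Sorkin random assignment conjectures. \emph{Random Structures Algorithms}, 27:413--444, 2005.

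\bibitem{Pitman} J.~Pitman. Coalescent random forests. \emph{J. Combin. Theory Ser. A}, 85:165--193, 1999.

\bibitem{TGGS} M.~Turkensteen, D.~Ghosh, B.~Goldengorin and G.~Sierksma. Tolerance-based branch and bound algorithms for the ATSP. \emph{European J. Oper. Res.}, 189:775--788, 2008.

\end{thebibliography}

\end{document}
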